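\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newtheorem*{assumptionS}{Assumption (S)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\N}{N_0}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\Ext}{\mathcal{E}}
\newcommand{\Sec}{\mathrm{S}}
\newcommand{\MO}{\mathrm{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{D}
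\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}

\title[Optimal off-diagonal bounds]{Optimal off-diagonal bounds for the Dirichlet--to--Neumann operator on Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\N$ be the Dirichlet--to--Neumann operator of a real symmetric elliptic system with H\"older continuous coefficients on a bounded Lipschitz domain of $\R^{n+1}$. We determine all $p\le q$ and $\gamma\ge0$ for which
\[
\|\ind_F\e^{-t\N}\ind_Ef\|_q\lesssim(t\wedge1)^{\frac nq-\frac np}\Bigl(1+\frac{\dist(E,F)}t\Bigr)^{-\gamma}\|\ind_Ef\|_p
\]
holds for every such domain and system. The conditions are that $1/p$ and $1/q$ lie within $1/n$ of $1/2$ and that $\gamma\le\min\{1,1+\frac np-\frac n2,1+\frac n2-\frac nq\}$. We deduce analyticity and maximal regularity on $\L^p$ in the optimal range of $p$. The counterexamples also show that the Agmon--Miranda maximum principle fails for some real symmetric second order systems with constant coefficients on Lipschitz domains of dimension at least four.
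\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subseteq\R^d$, $d=n+1\ge2$, be a bounded Lipschitz domain with boundary $\Gamma$. We study systems $\mathcal L=-\Div A\nabla$ of size $m\ge1$ whose bounded coefficients satisfy, for some $c>0$,
\begin{equation}\label{ell}
\Re A(x)\xi\cdot\overline\xi\ge c|\xi|^2\qquad(x\in\Omega,\ \xi\in\C^{dm}).
\end{equation}
The Dirichlet--to--Neumann operator $\N$ sends the boundary values of a solution of $\mathcal LU=0$ to its conormal derivative. It is a non-local operator of order one, and $-\N$ generates an analytic semigroup on $\L^2(\Gamma)$. Our subject is the off-diagonal bound
\begin{equation}\label{ode}
\|\ind_F\e^{-z\N}\ind_Ef\|_q\lesssim(|z|\wedge1)^{\frac nq-\frac np}\Bigl(1+\frac{\dist(E,F)}{|z|}\Bigr)^{-\gamma}\|\ind_Ef\|_p
\end{equation}
for measurable sets $E,F\subseteq\Gamma$.

For real scalar equations with H\"older continuous coefficients on $\mathrm C^{1+\kappa}$ domains, ter Elst and Ouhabaz proved Poisson bounds for the heat kernel, first in the symmetric case \cite{EO1} and then in general \cite{EO2}. In the symmetric case these lead to the order $\gamma=1+\frac np-\frac nq$, see \cite[Sec.~4]{BO}. For systems on Lipschitz domains, the best result we know is due to Bechtel and Ouhabaz \cite{BO}. For real, symmetric and H\"older continuous coefficients they obtain \eqref{ode} with $\gamma=1$ if $1<p\le2\le q<\infty$ and $p',q\le\frac{2n}{n-1}$. For $n=1$ they deduce analyticity and maximal regularity on $\L^p$, $1<p<\infty$.

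We find the exact range and the exact order for this class of systems. Put
\[
I_n=\Bigl\{p\in[1,\infty]:\Bigl|\frac1p-\frac12\Bigr|\le\frac1n\Bigr\},\qquad
\gamma(p,q)=\min\Bigl\{1,\ 1+\frac np-\frac n2,\ 1+\frac n2-\frac nq\Bigr\}.
\]
Thus $I_n=[1,\infty]$ if $n\le2$, and $I_n=[\frac{2n}{n+2},\frac{2n}{n-2}]$ otherwise.

\begin{theorem*}[Off-diagonal estimates]
Let $A$ be real, symmetric and H\"older continuous, and let $\varphi<\pi/2$. For all $p\le q$ in $I_n$, the bound \eqref{ode} holds for $|\arg z|<\varphi$ with $\gamma=\gamma(p,q)$.
\end{theorem*}

\begin{theorem*}[Optimality]
Let $n\ge1$, $1\le p\le q\le\infty$ and $\gamma\ge0$. If $p\notin I_n$, or $q\notin I_n$, or $\gamma>\gamma(p,q)$, then \eqref{ode} fails, already for real $z$, for some bounded Lipschitz domain and some real symmetric system with smooth coefficients.
\end{theorem*}

\begin{theorem*}[$\L^p$-bounds]
Let $A$ be real, symmetric and H\"older continuous. If $p\in I_n\cap(1,\infty)$, then $\{\e^{-t\N}\}_{t\ge0}$ extends to an analytic semigroup of angle $\pi/2$ on $\L^p(\Gamma)$ with maximal regularity. If $n\le2$, it is also analytic of angle $\pi/2$ on $\L^1(\Gamma)$ and on $\mathrm C(\Gamma)$.
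\end{theorem*}

For each individual domain and system, the range can be enlarged a little; see Theorem~\ref{thm:main}.

These results bear on the three problems posed in \cite{BO}. The first asks for $\L^2\to\L^q$ bounds of order $1+\frac n2-\frac nq$. They hold for $q$ close to $2$, depending on the domain and the system. For each fixed $q>2$ they can fail, even for the Laplacian (Remark~\ref{rem:laplace}). The third asks about extrapolation to $\L^p$ for all $p$, including $p=1$, and to $\mathrm C(\Gamma)$. The answer is yes for $n\le2$ and no for $n\ge3$. The second concerns rough or complex coefficients. Section~\ref{sec:rough} shows that $\L^2$ bounds of some positive order always hold, while order one can fail for continuous coefficients.

The proof in \cite{BO} uses Shen's commutator estimate \cite{Sh2} on $\Gamma$. We work in $\Omega$ instead, where the resolvent of $\N$ is given by a Robin problem. Section~\ref{sec:local} derives local estimates for this problem, uniform in the Robin parameter, from the $\L^2$ theory of Kenig and Shen \cite{KS}. The cut-off identity and the smoothing of the coefficients used there follow \cite{Sh2}. Improving $\L^2$ estimates by reverse H\"older inequalities is a classical device, see \cite{DKV,Sh1}, and the exponent $\frac{2n}{n-2}$ is the one that Shen found for the Dirichlet problem \cite{Sh1}. Section~\ref{sec:ode} turns the local estimates into off-diagonal bounds.

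Optimality requires solutions that behave almost like $|x|^{1-n/2}$ at a boundary point. Singularities outside thin cones were studied by Maz'ya, Nazarov and Plamenevskii \cite{MNP}. Pipher and Verchota \cite{PV1,PV2} used such cones to obtain sharp counterexamples for polyharmonic equations. In Section~\ref{sec:cone} we transfer the polyharmonic singularity to second order systems by penalizing the curl of a tensor field, and then from Dirichlet to Neumann conditions by duality. As a by-product, the range in \cite{Sh1} is sharp for second order systems, and the Agmon--Miranda maximum principle fails when $d\ge4$ (Corollary~\ref{cor:AM}). That principle holds for $d=3$ \cite{DK}, and the case $d\ge4$ is listed as open in \cite[Sec.~1]{Sh2}. Section~\ref{sec:opt} proves the optimality theorem.

The following question is not settled here.

\begin{problem}
The size of our examples grows with $n$. What are the optimal range and order for fixed $m$? For instance, what is the optimal order when $m=1$ and $n\ge3$?
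\end{problem}

\subsection*{Notation}
We write $p'$ for the conjugate exponent, $2^*=\frac{2n}{n-2}$ if $n\ge3$, and $\Sec_\varphi=\{z\ne0:|\arg z|<\varphi\}$. The symbol $(\cdot,\cdot)$ is the inner product of $\L^2(\Gamma)$ unless indicated otherwise. For $x\in\Gamma$, the sets $\Gamma(x,\rho)$ and $\Omega(x,\rho)$ are the intersections of the ball $B(x,\rho)$ with $\Gamma$ and $\Omega$. Functions are vector valued.

\section{Preliminaries}

\subsection{Dirichlet--to--Neumann operators}
For $U,V\in\W^{1,2}(\Omega)$ put $\fra(U,V)=\int_\Omega A\nabla U\cdot\overline{\nabla V}$. Call $U$ \emph{harmonic} if $\fra(U,V)=0$ for all $V\in\W^{1,2}_0(\Omega)$. Each $f\in\mathrm H^{1/2}(\Gamma)$ is the trace of a unique harmonic function $\Ext f$. The operator $\N$ is associated with the form $\frb(f,g)=\fra(\Ext f,\Ext g)$, see \cite[Sec.~2]{BO}. In this formula $\Ext g$ can be replaced by any function with trace $g$. Until Section~\ref{sec:rough} we impose the following.

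\begin{assumptionS}
The matrix $A$ is real, symmetric, and H\"older continuous of some order $\kappa\in(0,1)$.
\end{assumptionS}

We extend $A$ to $\R^d$ with the same properties. The operator $\N$ is self-adjoint and non-negative. Fix $\omega<\pi$. For $\lambda\ne0$ with $|\arg\lambda|\le\omega$ we have
\begin{equation}\label{sector}
|a+\lambda b|\gtrsim a+|\lambda|b\qquad(a,b\ge0).
\end{equation}
Hence $(\lambda+\N)^{-1}f$ is the trace of the unique solution $U\in\W^{1,2}(\Omega)$ of the Robin problem
\begin{equation}\label{robin}
\fra(U,V)+\lambda(U,V)=(f,V)\qquad(V\in\W^{1,2}(\Omega)).
\end{equation}

\subsection{The $\L^2$ theory}
Write $H^*$ for the non-tangential maximal function of $H$. The next result is \cite[Thms.~1.1 and 1.3]{KS}; for the constants see \cite[Rem.~1.6]{KS}. The periodicity assumed there is no restriction on a bounded domain.

\begin{proposition}[Kenig--Shen]\label{prop:KS}
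Let $G\subseteq\R^d$, $d\ge3$, be a bounded Lipschitz domain with connected boundary, and let $H\in\W^{1,2}(G)$ be harmonic. Then
\begin{enumerate}
\item[(i)] $\|H^*\|_{\L^2(\partial G)}\lesssim\|H\|_{\L^2(\partial G)}$;
\item[(ii)] $\|(\nabla H)^*\|_{\L^2(\partial G)}\lesssim\|\partial_\nu H\|_{\L^2(\partial G)}$ if the weak conormal derivative $\partial_\nu H$ belongs to $\L^2(\partial G)$.
\end{enumerate}
The constants depend only on $d$, $m$, the ellipticity and H\"older bounds of $A$, and the Lipschitz character and diameter of $G$.
\end{proposition}

In Section~\ref{sec:opt} we also use that Lipschitz functions $f$ belong to $\dom(\N)$, with
\begin{equation}\label{reg}
\|\N f\|_2\lesssim\|f\|_{\W^{1,2}(\Gamma)};
\end{equation}
see \cite[Thm.~1.2]{KS} and \cite[Sec.~1]{Sh2}.

\subsection{Off-diagonal estimates}
\begin{definition}
The family $\{\e^{-z\N}\}_{z\in\Sec_\varphi}$ satisfies \emph{$\L^p\to\L^q$ off-diagonal estimates of order $\gamma$} if \eqref{ode} holds for all $z\in\Sec_\varphi$, all measurable $E,F\subseteq\Gamma$ and all $f\in\L^p\cap\L^2$. The same terminology applies to $\{\e^{-t\N}\}_{t>0}$.
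\end{definition}

By self-adjointness, these estimates hold for $(p,q)$ if and only if they hold for $(q',p')$.

\section{Local estimates for the Robin problem}\label{sec:local}

In this section and the next we fix $\varphi\in(0,\pi/2)$ and $\omega\in(\pi/2+\varphi,\pi)$. We let $\lambda\neq0$ satisfy $|\arg\lambda|\le\omega$. No constant depends on $\lambda$.

Let $\Gamma$ be locally the graph of a Lipschitz function $\psi$, and write $[x',s]=(x',\psi(x')+s)$. For an open cube $Q_\rho\subseteq\R^n$ of side $2\rho$, put
\[
D_\rho=\{[x',s]:x'\in Q_\rho,\ 0<s<\rho\}.
\]
We identify the bottom of $D_\rho$ with $Q_\rho$. Call $U\in\W^{1,2}(D_\rho)$ a \emph{$\lambda$-solution in $D_\rho$ with datum $f$} if \eqref{robin} holds for all $V$ that vanish near the top and the sides of $D_\rho$. Its trace on the bottom is denoted by $u$. Finally, put
\[
(\nabla U)^*_\rho(x')=\sup\{|\nabla U[y',s]|:|y'-x'|_\infty<s<\rho\}.
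\]

\begin{lemma}\label{lem:L2}
Let $\rho\le1$ and let $U$ be a $\lambda$-solution in $D_{8\rho}$ with datum $f\in\L^2$. Then
\[
\Bigl(\fint_{Q_\rho}\bigl((\nabla U)^*_\rho+|\lambda u|\bigr)^2\Bigr)^{1/2}\lesssim\frac1\rho\Bigl(\fint_{D_{8\rho}}|U|^2\Bigr)^{1/2}+\Bigl(\fint_{Q_{8\rho}}|f|^2\Bigr)^{1/2}.
\]
Moreover, $u\in\W^{1,2}(Q_\rho)$ and $|\nabla u|\lesssim(\nabla U)^*_\rho$ almost everywhere.
\end{lemma}

\begin{proof}
We rescale to $\rho=1$, which does not increase the H\"older bound of $A$. We may assume $d\ge3$, since for $d=2$ we can add a variable on which $U$, $\psi$ and $A$ do not depend. Put $\Theta=\|U\|_{\L^2(D_8)}+\|f\|_{\L^2(Q_8)}$. The usual Caccioppoli argument, together with \eqref{sector} and the trace inequality, gives $\|U\|_{\W^{1,2}(D_7)}\lesssim\Theta$.

\textbf{Step 1}: $|\lambda|\,\|u\|_{\L^2(Q_4)}\lesssim\Theta$.

Let $G=D_7$. Choose a smooth real cut-off $\eta$ equal to $1$ on $D_4$ and to $0$ on $G\setminus D_5$. Let $h$ be the trace of $\eta U$ on $\partial G$, and let $H$ be its harmonic lifting to $G$. By symmetry, $\fra_G(\eta U,H)=\fra_G(H,H)\ge0$. Testing the equation with $\eta H$ and putting $v=\nabla\eta\otimes U$, we get
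\begin{equation}\label{ident}
\fra_G(H,H)+\lambda\|h\|_2^2=(\eta f,h)+\int_GAv\cdot\overline{\nabla H}-\int_GA\nabla U\cdot(\nabla\eta\otimes\overline H).
\end{equation}
For $0<s<5$, the trace inequality, interior gradient estimates and Proposition~\ref{prop:KS}(i) give
\[
\|v[\cdot,s]\|_{\L^2(Q_5)}\lesssim\Theta,\qquad\|H[\cdot,s]\|_{\L^2(Q_5)}+s\|\nabla H[\cdot,s]\|_{\L^2(Q_5)}\lesssim\|h\|_2.
\]
So the first and third terms on the right of \eqref{ident} are $\lesssim\Theta\|h\|_2$.

For the second term, let $\widetilde A[x',s]$ be the value at $[x',s]$ of the mollification of $A$ at scale $s$. Then $|A-\widetilde A|+s|\nabla\widetilde A|\lesssim s^\kappa$. Write $A=\widetilde A+(A-\widetilde A)$ and integrate the first part by parts. This yields
\begin{align*}
\Bigl|\int_GAv\cdot\overline{\nabla H}\Bigr|&\lesssim\int_{Q_5}|v||h|+\int_{D_5}\Bigl(|\nabla v||H|+s^{\kappa-1}|v|\bigl(|H|+s|\nabla H|\bigr)\Bigr)\\
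&\lesssim\Theta\|h\|_2\Bigl(1+\int_0^5s^{\kappa-1}\,ds\Bigr).
\end{align*}
Now \eqref{sector} and \eqref{ident} give $|\lambda|\|h\|_2\lesssim\Theta$.

\textbf{Step 2}: The gradient.

Test the equation with Lipschitz approximations of $\ind_{D_t}V$, for $V$ in a countable dense set of smooth functions. For almost every $t\in(3,4)$ this shows that the weak conormal derivative of $U$ on $\partial D_t$ equals $f-\lambda u$ on the bottom and $\nu\cdot A\nabla U$ elsewhere. By Step~1 and the coarea formula, we can choose $t$ such that its $\L^2$ norm is $\lesssim\Theta$. The domains $D_t$ have uniformly bounded Lipschitz character, so Proposition~\ref{prop:KS}(ii) gives $\|(\nabla U)^*_1\|_{\L^2(Q_1)}\lesssim\Theta$.

Finally, $U[\cdot,s]\to u$ in $\L^2(Q_1)$ as $s\to0$, and the gradients of these functions are dominated by a multiple of $(\nabla U)_1^*$. This proves the last claim.
\end{proof}

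\begin{proposition}\label{prop:gehring}
There is $r>2$ with $\frac1r>\frac12-\frac1n$ such that the following holds for $\tau\in\{2,r\}$. If $\rho\le\frac12$ and $U$ is a $\lambda$-solution in $D_{16\rho}$ with datum $f\in\L^\tau$, then
\[
\Bigl(\fint_{Q_\rho}(|\nabla u|+|\lambda u|)^\tau\Bigr)^{1/\tau}\lesssim\frac1\rho\Bigl(\fint_{D_{16\rho}}|U|^2\Bigr)^{1/2}+\Bigl(\fint_{Q_{16\rho}}|f|^\tau\Bigr)^{1/\tau}.
\]
\end{proposition}

\begin{proof}
Put $g=(\nabla U)^*_{2\rho}+|\lambda u|$ on $Q_{2\rho}$. Lemma~\ref{lem:L2} bounds the quadratic mean of $g$ by the right-hand side.

Let $Q$ be a cube of side $2\rho'$ with $8Q\subseteq Q_{2\rho}$. Let $D$ be the box over $8Q$, and let $c$ be the mean of $u$ on $8Q$. Then $U-c$ is a $\lambda$-solution in $D$ with datum $f-\lambda c$, and $|\lambda c|\le\fint_{8Q}g$. With $\sigma=\frac{2d}{d+2}\in[1,2)$, the Sobolev--Poincar\'e inequality gives
\[
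\frac1{\rho'}\Bigl(\fint_D|U-c|^2\Bigr)^{1/2}\lesssim\Bigl(\fint_D|\nabla U|^\sigma\Bigr)^{1/\sigma}\le\Bigl(\fint_{8Q}g^\sigma\Bigr)^{1/\sigma}.
\]
A point of height $s\ge\rho'$ in the cone over some $x'\in Q$ also lies in the cones over a fixed proportion of $8Q$. Hence $(\nabla U)^*_{2\rho}\le(\nabla U)^*_{\rho'}+C\fint_{8Q}g$ on $Q$. Lemma~\ref{lem:L2} for $U-c$ therefore yields
\[
\Bigl(\fint_Qg^2\Bigr)^{1/2}\lesssim\Bigl(\fint_{8Q}g^\sigma\Bigr)^{1/\sigma}+\Bigl(\fint_{8Q}|f|^2\Bigr)^{1/2}.
\]
By a covering argument, $8Q$ can be replaced by $2Q$. Gehring's lemma \cite[Ch.~V, Prop.~1.1]{Gia} now gives
\[
\Bigl(\fint_{Q_\rho}g^r\Bigr)^{1/r}\lesssim\Bigl(\fint_{Q_{2\rho}}g^2\Bigr)^{1/2}+\Bigl(\fint_{Q_{2\rho}}|f|^r\Bigr)^{1/r}
\]
for all $r>2$ close to $2$. Since $|\nabla u|+|\lambda u|\lesssim g$, the claim follows.
\end{proof}

We fix one such $r$ for all charts of a finite covering of $\Gamma$, and put
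\[
a(q)=n\max\Bigl\{\frac1r-\frac1q,\,0\Bigr\}.
\]

\begin{corollary}\label{cor:local}
{\rm(i)} For $\tau\in\{2,r\}$ and $u\in\dom(\N)$ one has $\|u\|_{\W^{1,\tau}(\Gamma)}\lesssim\|(1+\N)u\|_\tau$.

{\rm(ii)} There is $\rho_0>0$ with the following property. Let $x\in\Gamma$, $|\lambda|^{-1}\le\rho\le\rho_0$ and $a(q)<1$. If $U\in\W^{1,2}(\Omega)$ satisfies $\fra(U,V)+\lambda(U,V)=0$ for all $V$ supported in $B(x,2\rho)$, then
\[
\|U\|_{\L^q(\Gamma(x,\rho))}\lesssim(|\lambda|\rho)^{a(q)-1}\rho^{\frac nq-\frac d2}\|U\|_{\L^2(\Omega(x,2\rho))}.
\]
\end{corollary}

\begin{proof}
For (i), apply Proposition~\ref{prop:gehring} with $\lambda=1$ on finitely many cubes, and use the energy estimate $\|\Ext u\|_{\W^{1,2}(\Omega)}\lesssim\|(1+\N)u\|_2$.

For (ii), cover $\Gamma(x,\rho)$ by boundedly many cubes of size comparable to $\rho$ whose enlarged boxes lie in $B(x,2\rho)$. On each cube,
\[
\|\nabla u\|_r+|\lambda|\|u\|_r\lesssim\rho^{\frac nr-1-\frac d2}\|U\|_{\L^2(\Omega(x,2\rho))}.
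\]
If $q\le r$, use H\"older's inequality. If $q>r$, use $\rho^{-1}\le|\lambda|$ and the Gagliardo--Nirenberg inequality
\[
\|u\|_q\lesssim\|u\|_r^{1-a(q)}\bigl(\|\nabla u\|_r+\rho^{-1}\|u\|_r\bigr)^{a(q)}.\qedhere
\]
\end{proof}

\section{From local estimates to off-diagonal bounds}\label{sec:ode}

Put $J_r=\{p\in[1,\infty]:a(p)<1\text{ and }a(p')<1\}$ and
\begin{align*}
\gamma_r(p,q)&=1+\tfrac np-\tfrac nq-a(q)-a(p')\\
&=1+n\bigl(\min\{\tfrac1p,\tfrac1{r'}\}-\max\{\tfrac1q,\tfrac1r\}\bigr).
\end{align*}
Since $r>2$, we have $I_n\subseteq J_r$, and $\gamma_r(p,q)\ge\gamma(p,q)$ for $p\le q$. If $p\le q$ lie in $J_r$, then $\gamma_r(p,q)>0$. Indeed, it equals $1-a(p)$ if $p>r$, it equals $1-a(q')$ if $q<r'$, and it is at least $1$ otherwise. The next result therefore contains the first theorem of the introduction.

\begin{theorem}\label{thm:main}
For all $p\le q$ in $J_r$, the family $\{\e^{-z\N}\}_{z\in\Sec_\varphi}$ satisfies $\L^p\to\L^q$ off-diagonal estimates of order $\gamma_r(p,q)$. In particular, the order is $1+\frac np-\frac nq$ when $r'\le p\le q\le r$.
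\end{theorem}

We treat nearby and distant balls in two separate lemmas.

\begin{lemma}\label{lem:near}
If $p\le2\le q$ lie in $J_r$ and $z\in\Sec_\varphi$, then $\|\e^{-z\N}\|_{p\to q}\lesssim(|z|\wedge1)^{\frac nq-\frac np}$.
\end{lemma}

\begin{proof}
By duality, the semigroup law and $\L^2$-contractivity, we may assume $p=2$ and $|z|\le1$. The spectral theorem and Corollary~\ref{cor:local}(i) give $\|\e^{-z\N}f\|_{\W^{1,2}}\lesssim|z|^{-1}\|f\|_2$. The Gagliardo--Nirenberg inequality then proves the claim for $2\le q\le r$.

Now write $(1+\N)\e^{-z\N}=\e^{-z\N/2}(1+\N)\e^{-z\N/2}$ and use Corollary~\ref{cor:local}(i) with $\tau=r$. This gives
\[
\|\e^{-z\N}f\|_{\W^{1,r}}\lesssim|z|^{-1+\frac nr-\frac n2}\|f\|_2.
\]
A second application of the Gagliardo--Nirenberg inequality covers $q>r$.
\end{proof}

\begin{lemma}\label{lem:far}
Let $p\le q$ lie in $J_r$ and $z\in\Sec_\varphi$. If $|z|\le\rho\le\rho_0$ and $x,y\in\Gamma$ satisfy $|x-y|\ge4\rho$, then
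\begin{equation}\label{block}
\|\ind_{\Gamma(x,\rho)}\e^{-z\N}\ind_{\Gamma(y,\rho)}\|_{p\to q}\lesssim|z|^{\frac nq-\frac np}\Bigl(\frac{|z|}\rho\Bigr)^{\gamma_r(p,q)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $|\lambda|\rho\ge1$, let $f\in\L^p\cap\L^2$ be supported in $\Gamma(y,\rho)$, and let $U$ solve \eqref{robin}. Given $\Psi\in\L^2(\Omega)$ supported in $\Omega(x,2\rho)$, let $V$ solve
\[
\fra(V,\zeta)+\overline\lambda(V,\zeta)=\int_\Omega\Psi\cdot\overline\zeta\qquad(\zeta\in\W^{1,2}(\Omega)).
\]
Then $\int_\Omega U\cdot\overline\Psi=(f,V)$. Integration along vertical segments and $|\lambda|\rho\ge1$ show that, for every $x_0\in\Gamma$,
\[
\|V\|^2_{\L^2(\Omega(x_0,2\rho))}\lesssim\rho^2\bigl(\|\nabla V\|^2_{\L^2(\Omega)}+|\lambda|\|V\|^2_{\L^2(\Gamma)}\bigr).
\]
Use this with $x_0=x$ in the energy estimate for $V$, and then with $x_0=y$. The result is $\|V\|_{\L^2(\Omega(y,2\rho))}\lesssim\rho^2\|\Psi\|_2$.

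Apply Corollary~\ref{cor:local}(ii) to $V$ at $y$ with exponent $p'$, and take the supremum over $\Psi$. We obtain
\[
\|U\|_{\L^2(\Omega(x,2\rho))}\lesssim(|\lambda|\rho)^{a(p')-1}\rho^{\frac n{p'}-\frac d2+2}\|f\|_p.
\]
The same corollary, applied to $U$ at $x$, now gives
\begin{align*}
\|(\lambda+\N)^{-1}f\|_{\L^q(\Gamma(x,\rho))}&\lesssim(|\lambda|\rho)^{a(q)+a(p')-2}\rho^{1+\frac nq-\frac np}\|f\|_p\\
&=|\lambda|^{-1+\frac np-\frac nq}(|\lambda|\rho)^{-\gamma_r(p,q)}\|f\|_p.
\end{align*}
To conclude, insert this into $\e^{-z\N}=\frac1{2\pi i}\int\e^{\lambda z}(\lambda+\N)^{-1}\,d\lambda$, where the contour is the boundary of $\{\lambda\in\Sec_\omega:|\lambda|>|z|^{-1}\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\rho_0$ is the diameter of a dyadic cube of $\R^d$. For $|z|\ge\rho_0$ the claim follows from Lemma~\ref{lem:near}, because $\Gamma$ is bounded. So let $|z|<\rho_0$, and let $\rho_z$ be the smallest dyadic diameter with $\rho_z\ge|z|$.

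We use the half-open dyadic cubes of $\R^d$ that meet $\Gamma$. Call two cubes of diameter $\rho$ \emph{close} if their distance is less than $4\rho$. For dyadic $\rho\in[\rho_z,\rho_0]$, let $\mathcal P_\rho$ consist of the pairs $(Q,Q')$ of cubes of diameter $\rho$ that are not close but have close parents. For $\rho=\rho_0$ we drop the condition on the parents, and for $\rho=\rho_z$ we add all close pairs. The products $Q\times Q'$ so obtained partition $\Gamma\times\Gamma$. Hence
\begin{equation}\label{decomp}
\e^{-z\N}=\sum_\rho T_\rho,\qquad T_\rho=\sum_{(Q,Q')\in\mathcal P_\rho}\ind_Q\e^{-z\N}\ind_{Q'}.
\end{equation}

Each block of $T_\rho$ obeys the bound in \eqref{block}. For pairs that are not close this is Lemma~\ref{lem:far}. For close pairs we have $\rho\approx|z|$, and we use Lemma~\ref{lem:near} with the exponents $p\wedge2$ and $q\vee2$, together with H\"older's inequality on $Q$ and $Q'$.

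Each cube occurs in boundedly many pairs of $\mathcal P_\rho$. Since $p\le q$, the operator $T_\rho$ obeys the same bound as its blocks. Finally, $\ind_FT_\rho\ind_E=0$ unless $\rho\gtrsim\dist(E,F)$. As $\gamma_r(p,q)>0$, summing the geometric series proves \eqref{ode}.
\end{proof}

\subsection*{The semigroup on $\L^p$}
The next corollary contains the third theorem of the introduction, since $\varphi<\pi/2$ is arbitrary. As in \cite{KW} and \cite[Sec.~5]{BO}, $R$-boundedness comes from domination by maximal functions.

\begin{corollary}
For every finite $p\in J_r$, the family $\{\e^{-z\N}\}_{z\in\Sec_\varphi}$ extends to a bounded, strongly continuous and analytic semigroup on $\L^p(\Gamma)$. If $n\le2$, the same holds on $\mathrm C(\Gamma)$. If $p\in J_r\cap(1,\infty)$, the family is $R$-bounded on $\L^p(\Gamma)$, and its generator has maximal regularity.
\end{corollary}

\begin{proof}
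Boundedness is the case $p=q$ and $E=F=\Gamma$ of Theorem~\ref{thm:main}. Analyticity follows from the $\L^2$ case by density. So does strong continuity, where for $p>2$ we interpolate with a larger exponent in $J_r$.

Let $n\le2$. Then $J_r=[1,\infty]$, and $\e^{-z\N}$ maps $\L^2$ into $\W^{1,r}(\Gamma)\subseteq\mathrm C(\Gamma)$, analytically in $z$. Constants are fixed by the semigroup. Applying Theorem~\ref{thm:main} to $f-f(x)$ therefore gives, for $\delta>0$,
\[
|\e^{-z\N}f(x)-f(x)|\lesssim\sup_{\Gamma(x,2\delta)}|f-f(x)|+(|z|/\delta)^{\gamma_r(\infty,\infty)}\|f\|_\infty.
\]
This proves strong continuity on $\mathrm C(\Gamma)$.

For $R$-boundedness we may assume $p\ge2$, by duality. Choose a finite $q\in J_r$ with $q>p\vee r$, and put $s=r'$. Write $\MO_sf=(\MO|f|^s)^{1/s}$, where $\MO$ is the Hardy--Littlewood maximal operator on $\Gamma$. Note that $\gamma_r(s,q)+\frac nq-\frac ns=1-a(q)>0$. So by \eqref{block}, each block in \eqref{decomp} satisfies
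\begin{align*}
|(\ind_Q\e^{-z\N}\ind_{Q'}f,g)|&\lesssim(|z|/\rho)^{1-a(q)}\rho^{\frac nq-\frac ns}\|\ind_{Q'}f\|_s\|\ind_Qg\|_{q'}\\
&\lesssim(|z|/\rho)^{1-a(q)}\int_{\Gamma(x_Q,\rho)}\MO_sf\,\MO_{q'}g,
\end{align*}
where $x_Q\in Q\cap\Gamma$. Summing, we get
\[
|(\e^{-z\N}f,g)|\lesssim\int_\Gamma\MO_sf\,\MO_{q'}g.
\]
For $|z|\ge\rho_0$ this follows directly from Lemma~\ref{lem:near}.

Since $s<2\wedge p$ and $q'<2\wedge p'$, the Fefferman--Stein inequality \cite{GLY} bounds $\MO_s$ on $\L^p(\ell^2)$ and $\MO_{q'}$ on $\L^{p'}(\ell^2)$. Hence
\[
\Bigl\|\Bigl(\sum_j|\e^{-z_j\N}f_j|^2\Bigr)^{1/2}\Bigr\|_p\lesssim\Bigl\|\Bigl(\sum_j|f_j|^2\Bigr)^{1/2}\Bigr\|_p,
\]
which is $R$-boundedness. Maximal regularity follows from Weis' theorem \cite[Thm.~4.2]{We}.
\end{proof}

\section{Singular solutions outside a thin cone}\label{sec:cone}

Let $B$ be the open unit ball of $\R^d$, and put $C_\theta=\{x:|x'|\le-\theta x_d\}$ for $0<\theta\le1$. For such a cone $C$, the set $O=B\setminus C$ is a Lipschitz domain.

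\begin{theorem}\label{thm:sing}
Let $n\ge1$ and $0<\eps<\frac12$.
\begin{enumerate}
\item[(i)] There are a cone $C=C_\theta$, a constant real symmetric matrix $A$ satisfying \eqref{ell}, and a non-zero harmonic function $W\in\W^{1,2}(O)$ that vanishes on $\partial C\cap B$ and satisfies
\begin{equation}\label{hom}
W(x/2)=\beta W(x)\quad\text{for some }\beta\in\C\text{ with }|\beta|>2^{\frac n2-1-\eps}.
\end{equation}
\item[(ii)] If $n\ge3$, the same holds, for another $A$, with $\partial_\nu W=0$ on $\partial C\cap B$ in place of the Dirichlet condition.
\end{enumerate}
\end{theorem}

We obtain $W$ as an eigenvector of a dilation operator, in three successive approximations. Each uses the following variant of a standard fact about collectively compact operators \cite{An}.

\begin{lemma}\label{lem:eig}
Let $T$ be a bounded operator on a separable Hilbert space, and let $X_j$, $j\ge1$, be closed $T$-invariant subspaces. Suppose that
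\begin{enumerate}
\item[(a)] the set $\bigcup_j\{Tx:x\in X_j,\ \|x\|\le1\}$ is relatively compact;
\item[(b)] there are $x_0\ne0$ and $\mu\ne0$ with $Tx_0=\mu x_0$ and $\dist(x_0,X_j)\to0$.
\end{enumerate}
Then every neighborhood of $\mu$ contains an eigenvalue of some $T|_{X_j}$.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the orthogonal projection onto $X_j$, and put $S_j=T\Pi_j$. Along a subsequence, $\Pi_j$ converges in the weak operator topology. By (a), $S_j$ then converges strongly to a compact operator $S$.

Suppose the claim fails. Non-zero eigenvalues of the compact operator $S_j$ are eigenvalues of $T|_{X_j}$. So there is a closed disc centered at $\mu$, not containing $0$, that lies in the resolvent set of every $S_j$. We choose it so that its boundary misses the spectrum of $S$.

The resolvents of the $S_j$ are uniformly bounded on this circle. Otherwise, along a subsequence, there are $z_j\to z$ on the circle and unit vectors $x_j$ with $(z_j-S_j)x_j\to0$. By (a), a subsequence of $x_j$ converges to a unit vector $x$, and $Sx=zx$, which is impossible.

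The maximum principle now bounds $\|(\mu-S_j)^{-1}\|$ uniformly. This contradicts $(\mu-S_j)x_0=T(x_0-\Pi_jx_0)\to0$.
\end{proof}

\subsection{The polyharmonic equation}
Put $k=\lfloor n/2\rfloor+1$ and $\sigma=k-\frac n2>0$. The phenomenon in the next lemma is the one behind the counterexamples in \cite{PV1,PV2}. We include a proof.

\begin{lemma}\label{lem:poly}
There are a cone $C$ and a non-zero $\Phi\in\W^{k,2}(B)$ such that $\Phi=0$ on $C$, $\Delta^k\Phi=0$ in $O$, and $\Phi(x/2)=\beta_0\Phi(x)$ with $|\beta_0|>2^{-\sigma-\eps}$.
\end{lemma}

\begin{proof}
Let $\Phi_0(x)=(|x|+x_d)^\sigma$. We first show that $\Delta^k\Phi_0=0$ off the ray $\{-te_d:t\ge0\}$. Put $c(a)=a(a+n-1)$. For a function $v$ on the unit sphere $S$ we have $\Delta(|x|^av)=|x|^{a-2}(\Delta_S+c(a))v$. The function $w=1+x_d$ on $S$ satisfies $|\nabla_Sw|^2=w(2-w)$ and $\Delta_Sw=n(1-w)$. Hence
\[
(\Delta_S+c(a))w^a=a(2a+n-2)w^{a-1}.
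\]
Since $c(a)=c(1-n-a)$, the numbers $c(\sigma-2i)$, $0\le i<k$, are a permutation of the numbers $c(\sigma-i)$, $0\le i<k$. Thus, on $S$,
\[
\Delta^k\Phi_0=\prod_{i=0}^{k-1}(\Delta_S+c(\sigma-i))\,w^\sigma=w^{\sigma-k}\prod_{i=0}^{k-1}(\sigma-i)(2\sigma-2i+n-2),
\]
and the factor with $i=k-1$ vanishes.

We apply Lemma~\ref{lem:eig} in $\W^{k,2}(B)$ with $T\Phi=\Phi(\cdot/2)$, $x_0=\Phi_0$ and $\mu=2^{-\sigma}$. Put $O_j=B\setminus C_{1/j}$. Let $X_j$ consist of the $\Phi$ that vanish on $C_{1/j}$ and satisfy
\[
\int\nabla^k\Phi\cdot\overline{\nabla^k\zeta}=0\qquad(\zeta\in\W^{k,2}_0(O_j)).
\]

We check (b). On $S$ we have $w=\frac12|x+e_d|^2$. Cutting off $w^\sigma$ within distance $h$ of $-e_d$ therefore changes it by $O(h^{2\sigma-k+n/2})=O(h^\sigma)$ in $\W^{k,2}(S)$. Since $\sigma>k-\frac d2$, homogeneous extension gives functions $\widetilde\Phi_j$ that vanish on $C_{1/j}$ and converge to $\Phi_0$ in $\W^{k,2}(B)$. Choose $\zeta_j\in\W^{k,2}_0(O_j)$ with $\widetilde\Phi_j+\zeta_j\in X_j$. As $\Phi_0$ is polyharmonic in $O_j$, we have $\|\nabla^k\zeta_j\|_2\le\|\nabla^k(\widetilde\Phi_j-\Phi_0)\|_2\to0$.

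We check (a). Let $\Phi_i\in X_{j_i}$ be a bounded sequence. We may assume that $j_i$ is non-decreasing and that $\Phi_i\to\Phi$ weakly. Let $0\le\eta\in\mathrm C_0^\infty(B)$ equal $1$ on $\frac12B$. For $l\ge i$, the function $\eta\Phi_i$ is a test function for $\Phi_l$. Letting $l\to\infty$ and then $i\to\infty$, we see that $\int\nabla^k\Phi\cdot\overline{\nabla^k(\eta\Phi)}=0$. The same identity holds for each $\Phi_i$. The terms in which $\eta$ is differentiated converge by Rellich's theorem. Hence $\int\eta|\nabla^k\Phi_i|^2\to\int\eta|\nabla^k\Phi|^2$, and $\Phi_i\to\Phi$ in $\W^{k,2}(\frac12B)$.
\end{proof}

\subsection{Penalization}
Fix the cone $C$ from Lemma~\ref{lem:poly}. We consider two settings at once.
\begin{itemize}
\item In the \emph{Dirichlet setting}, $\mathcal V$ and $\mathcal Y$ consist of the functions in $\W^{1,2}(B)$ and $\W^{\ell+1,2}(B)$, respectively, that vanish on $C$.
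\item In the \emph{Neumann setting}, $\mathcal V=\W^{1,2}(O)$ and $\mathcal Y=\W^{\ell+1,2}(O)$.
\end{itemize}
In both, $\mathcal V_0$ is the closure in $\mathcal V$ of the functions vanishing near $\partial B$.

Let $P$ and $P_0$ be homogeneous differential operators of orders $1$ and $\ell$, with constant real coefficients, such that $PP_0=0$. For integers $K\ge1$ put
\[
J_Ku=(\nabla u,\sqrt K\,Pu),\qquad X_K=J_K\mathcal V\cap(J_K\mathcal V_0)^\perp\subseteq\L^2(O).
\]
The form $\|J_Ku\|_2^2$ belongs to a constant real symmetric matrix satisfying \eqref{ell}. Moreover, $J_Ku\in X_K$ means that $u$ is harmonic for this system, with homogeneous Dirichlet or Neumann condition on $\partial C\cap B$. The spaces $X_K$ are closed, and they are invariant under $TG=G(\cdot/2)$.

\begin{lemma}\label{lem:pen}
Suppose that every $u\in\mathcal V$ can be written as $u=P_0y+w$ with $y\in\mathcal Y$, $w\in\mathcal V$ and
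\begin{equation}\label{split}
\|y\|_{\W^{\ell+1,2}}\lesssim\|u\|_{\W^{1,2}},\qquad\|w\|_{\W^{1,2}}\lesssim\|Pu\|_2.
\end{equation}
Then the spaces $X_K$ satisfy condition {\rm(a)} of Lemma~\ref{lem:eig}.
\end{lemma}

\begin{proof}
Let $G_i=J_{K_i}u_i\in X_{K_i}$ be bounded. By Poincar\'e's inequality we may assume that $u_i$ is bounded in $\mathcal V$. Then $u_i=P_0y_i+K_i^{-1/2}w_i$, with $y_i$ bounded in $\mathcal Y$ and $w_i$ bounded in $\mathcal V$. Along a subsequence, $y_i\to y$ and $w_i\to w$ weakly, and $K_i^{-1/2}\to\delta\in[0,1]$. Thus, weakly,
\[
G_i=(\nabla P_0y_i+K_i^{-1/2}\nabla w_i,\,Pw_i)\ \longrightarrow\ G:=(\nabla P_0y+\delta\nabla w,\,Pw).
\]
With $\eta$ as in the previous proof, put
\[
\zeta_i=P_0(\eta(y_i-y))+K_i^{-1/2}\eta(w_i-w)\in\mathcal V_0.
\]
Since $PP_0=0$, Rellich's theorem gives $J_{K_i}\zeta_i=\eta(G_i-G)+o(1)$ in $\L^2(O)$. As $G_i\perp J_{K_i}\zeta_i$, it follows that $\int\eta|G_i-G|^2\to0$. Hence $TG_i$ converges.
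\end{proof}

To verify \eqref{split} we use the regularized Poincar\'e operators of Costabel and McIntosh \cite[Sec.~3]{CM}. Let $G\subseteq\R^d$ be a bounded domain that is star-shaped with respect to a ball $B'$. Then there are operators $R$ from $i$-forms to $(i-1)$-forms with three properties:
\begin{itemize}
\item they are bounded from $\W^{s,2}(G)$ to $\W^{s+1,2}(G)$ for all $s$;
\item $\mathbf dR+R\mathbf d=1$ on $i$-forms, $1\le i\le d-1$, where $\mathbf d$ is the exterior derivative;
\item $Rv(x)$ depends only on the values of $v$ in the convex hull of $B'\cup\{x\}$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:sing}(i)]
If $n=1$, then $k=1$ and we take $W=\Phi$. Let $n\ge2$. We use the Dirichlet setting with $\ell=k-1$ and $P_0=\nabla^\ell$. The unknown $u$ takes values in the symmetric $\ell$-tensors, and
\[
(Pu)_{ijI}=\partial_iu_{jI}-\partial_ju_{iI},
\]
where $I$ is a string of $\ell-1$ indices.

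\textbf{Step 1}: Condition (a).

We prove the following for all $\ell\ge0$ and $s\ge1$, with $P=0$ if $\ell=0$. If $u\in\W^{s,2}(B)$ is a symmetric $\ell$-tensor field that vanishes on $C$, then there is a scalar function $y$ that vanishes on $C$ and satisfies
\[
\|y\|_{\W^{s+\ell,2}}\lesssim\|u\|_{\W^{s,2}},\qquad\|u-\nabla^\ell y\|_{\W^{s,2}}\lesssim\|Pu\|_{\W^{s-1,2}}.
\]
The case $\ell=0$ is trivial. For the induction step, take the operators $R$ for $G=B$ and a ball $B'\subseteq C\cap B$. They preserve vanishing on the convex set $C\cap B$.

Put $v_I=R(\sum_ju_{jI}\,dx_j)$. This is a symmetric $(\ell-1)$-tensor field, and $\|v\|_{\W^{s+1,2}}\lesssim\|u\|_{\W^{s,2}}$. By the homotopy formula, $b=u-\nabla v$ satisfies $\|b\|_{\W^{s,2}}\lesssim\|Pu\|_{\W^{s-1,2}}$. Since $u$ is symmetric, $(Pv)_{ijI'}=b_{jiI'}-b_{ijI'}$ when $\ell\ge2$. Hence $\|Pv\|_{\W^{s,2}}\lesssim\|Pu\|_{\W^{s-1,2}}$. The induction hypothesis for $v$, with $s+1$ in place of $s$, completes the step. The case $s=1$ is \eqref{split}.

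\textbf{Step 2}: Condition (b).

Put $u_0=\nabla^{k-1}\Phi$ and $G_0=(\nabla u_0,0)$. Then $G_0=J_Ku_0$ for all $K$, and $TG_0=\mu G_0$ with $\mu=2^k\beta_0$. Thus $|\mu|>2^{\frac n2-\eps}$. Also $G_0\ne0$, because $\Phi$ is not a polynomial.

Choose $v_K\in\mathcal V_0=\W^{1,2}_0(O)$ with $G_0+J_Kv_K\in X_K$. Then
\[
\|J_Kv_K\|_2^2=-\int_O\nabla u_0\cdot\overline{\nabla v_K}.
\]
So $J_Kv_K$ is bounded, and every weak cluster point $v$ of $v_K$ satisfies $Pv=0$. Extend $v$ by zero to $\R^d$. Poincar\'e's lemma, applied $k-1$ times, gives $v=\nabla^{k-1}\zeta$. The function $\zeta$ is a polynomial on the connected set $\R^d\setminus\overline O$, so we may take $\zeta\in\W^{k,2}_0(O)$. Then $\int\nabla u_0\cdot\overline{\nabla v}=\int\nabla^k\Phi\cdot\overline{\nabla^k\zeta}=0$. Therefore $J_Kv_K\to0$.

Lemma~\ref{lem:eig} now gives an integer $K$ and a non-zero $J_KW\in X_K$ with $(\nabla W)(x/2)=\mu'\nabla W(x)$ and $|\mu'|>2^{\frac n2-\eps}$. As $W$ vanishes on $C$, this is \eqref{hom} with $\beta=\mu'/2$.
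\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}(ii)]
Let $A_D$, $W_D$ and $\mu'$ come from part (i), and let $m$ be the size of that system. We use the Neumann setting. The unknown is a skew-symmetric matrix $u=(u_{ij})$ with entries in $\C^m$, and
\[
Pu=A_D^{-1/2}\Div u,\qquad(\Div u)_i=\sum_j\partial_ju_{ij}.
\]
The Hodge star identifies $u$ with a $(d-2)$-form and $\Div$ with $\mathbf d$, up to sign. Let $P_0=\mathbf d$ on $(d-3)$-forms, so that $\ell=1$. The domain $O$ is star-shaped with respect to any ball in the interior of $(-C)\cap B$. Hence $u=\mathbf dRu+R\mathbf du$ gives \eqref{split}.

The field $A_D\nabla W_D$ is divergence free. So it equals $\Div u_0$ for some $u_0\in\mathcal V$, again by the homotopy formula. Put $G_0=(0,A_D^{1/2}\nabla W_D)$. Then $TG_0=\mu'G_0$, and
\[
J_K(K^{-1/2}u_0)=(K^{-1/2}\nabla u_0,Pu_0)\longrightarrow G_0.
\]

Let $v\in\mathcal V$ vanish near $\partial B$. Choose $\eta\in\mathrm C_0^\infty(B)$ equal to $1$ near the support of $v$. Since $\eta W_D\in\W^{1,2}_0(O)$ and $\Div\Div v=0$, we get
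\[
(G_0,J_Kv)_{\L^2(O)}=\sqrt K\int_O\nabla(\eta W_D)\cdot\overline{\Div v}=0.
\]
Thus $G_0\perp J_K\mathcal V_0$. The orthogonal projection of $J_K(K^{-1/2}u_0)$ onto $(J_K\mathcal V_0)^\perp$ therefore belongs to $X_K$ and converges to $G_0$. This is condition (b).

Lemma~\ref{lem:eig} gives a non-constant Neumann solution $W$ with $W(x/2)=\beta W(x)+c$ and $|\beta|>2^{\frac n2-1-\eps}$. Since $|\beta|>1$, subtracting a constant from $W$ removes $c$.
\end{proof}

\begin{remark}\label{rem:W}
By \eqref{hom}, $W$ extends to a solution in $\R^d\setminus C$. By elliptic regularity, it is real analytic there and smooth up to $\partial C\setminus\{0\}$.

Its trace and its conormal derivative cannot both vanish on $\partial C\setminus\{0\}$. Otherwise the extension by zero would be a solution in $\R^d\setminus\{0\}$, hence analytic, hence zero.

In case (i), the trace of $W$ on $\partial O$ is Lipschitz. In case (ii), its conormal derivative on $\partial O$ is bounded.
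\end{remark}

\begin{corollary}\label{cor:AM}
Let $d\ge4$ and $p>\frac{2(d-1)}{d-3}$. There are a bounded Lipschitz domain and a constant real symmetric system satisfying \eqref{ell} that has an unbounded solution $W\in\W^{1,2}$ with Lipschitz boundary values and $W^*\notin\L^p$.
\end{corollary}

\begin{proof}
Take $W$ from Theorem~\ref{thm:sing}(i) with $\frac n2-1-\eps>\frac np$, and a point $x_0$ with $W(x_0)\ne0$. Then $|W(2^{-j}x_0)|=|\beta|^j|W(x_0)|$. Hence $\|W^*\|_p\gtrsim|\beta|^j2^{-jn/p}$ for all $j$, and the right-hand side is unbounded.
\end{proof}

For $d=4$ the system just constructed is of Lam\'e type, namely $-(1+2K)\Delta+2K\nabla\Div$.

\section{Optimality of the range and of the order}\label{sec:opt}

\begin{theorem}\label{thm:opt}
Let $1\le p\le q\le\infty$ and $\gamma\ge0$. In each of the following cases there are a bounded Lipschitz domain and a real symmetric system with smooth coefficients for which $\{\e^{-t\N}\}_{t>0}$ does not satisfy $\L^p\to\L^q$ off-diagonal estimates of order $\gamma$:
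\begin{enumerate}
\item[(i)] $\gamma>1+\frac np-\frac n2$ or $\gamma>1+\frac n2-\frac nq$;
\item[(ii)] $\gamma>1$;
\item[(iii)] $p\notin I_n$ or $q\notin I_n$.
\end{enumerate}
In cases {\rm(i)} and {\rm(iii)} the coefficients can be chosen constant.
\end{theorem}

The next lemma converts lower bounds for $\N$ into lower bounds for the semigroup.

\begin{lemma}\label{lem:taylor}
Let $\eps>0$, and let $E,F\subseteq\Gamma$ have positive distance. For $j$ in an infinite set of positive integers, let $f_j$ and $g_j$ be Lipschitz functions supported in $E$ and $F$, respectively. Suppose that they are bounded in $\L^2$, that their $\W^{1,2}$ norms are $\lesssim2^j$, and that $|(\N f_j,g_j)|\gtrsim2^{-2\eps j}$. Put $t_j=2^{-(1+3\eps)j}$. Then, for large $j$,
\[
|(\e^{-t_j\N}f_j,g_j)|\gtrsim2^{-(1+5\eps)j}.
\]
\end{lemma}

\begin{proof}
By \eqref{reg}, $\|\N f_j\|_2+\|\N g_j\|_2\lesssim2^j$. Let $E'$ and $F'$ be neighborhoods of $E$ and $F$, of fixed width and at positive distance from each other. The $\L^2$ off-diagonal estimates of order $1$ bound $t^{-1}\e^{-t\N}f_j$ in $\L^2(\Gamma\setminus E')$. Letting $t\to0$, we get $\|\N f_j\|_{\L^2(\Gamma\setminus E')}\lesssim1$. Likewise, $\|\N g_j\|_{\L^2(\Gamma\setminus F')}\lesssim1$.

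Split $\N f_j$ and $\N g_j$ according to $E'$ and $F'$, and use the off-diagonal estimates once more. For $s\le2^{-j}$ this gives
\[
|(\e^{-s\N}\N f_j,\N g_j)|\lesssim s4^j+2^j\lesssim2^j.
\]
Since $(f_j,g_j)=0$, Taylor's formula reads
\[
(\e^{-t\N}f_j,g_j)=-t(\N f_j,g_j)+\int_0^t(t-s)(\e^{-s\N}\N f_j,\N g_j)\,ds.
\]
At $t=t_j$, the first term has modulus $\gtrsim t_j2^{-2\eps j}$, and the integral is $O(t_j2^{-3\eps j})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Let $\eps$ be small, and take $C$, $A$ and $W$ from Theorem~\ref{thm:sing}(i). By Remark~\ref{rem:W} and \eqref{hom}, there is $g\in\mathrm C_0^\infty(\frac12B\setminus\{0\})$ with $\fra(W,g)\ne0$. Put $g_j=2^{jn/2}g(2^j\cdot)$. On $\partial C$ we have
\[
\|g_j\|_s\approx2^{j(\frac n2-\frac ns)}\quad(1\le s\le\infty),\qquad\|g_j\|_{\W^{1,2}}\lesssim2^j.
\]
By scaling,
\begin{equation}\label{scale}
\fra(U,g_j)=2^{1-\frac n2}\fra(U(\cdot/2),g_{j-1}),\qquad\text{and hence}\quad|\fra(W,g_j)|\gtrsim2^{-\eps j}.
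\end{equation}

\textbf{Case (i).} By duality it suffices to treat $\gamma>1+\frac np-\frac n2$. Let $\Omega=O$, and let $f_j=f$ be the trace of $W$, which is supported in $\partial B$. Then $(\N f,g_j)=\fra(W,g_j)$, so Lemma~\ref{lem:taylor} applies. Estimates of order $\gamma$ would imply
\[
2^{-(1+5\eps)j}\lesssim t_j^{\gamma+\frac nq-\frac np}\|f\|_p\|g_j\|_{q'}.
\]
Letting $j\to\infty$, we get
\[
(1+3\eps)\bigl(\gamma+\tfrac nq-\tfrac np\bigr)\le1+5\eps+\tfrac nq-\tfrac n2.
\]
This is false for small $\eps$.

\textbf{Case (ii).} Here we need two conical points. Let $\iota(x)=6e_d-x$ and
\[
\Omega=B(3e_d,10)\setminus(C\cup\iota C),\qquad\Omega'=\Omega\setminus\tfrac12\overline B.
\]
Then $\Omega\cap B=O$, the set $\Omega'$ is connected, and both $\Omega$ and the system are invariant under $\iota$. Put $f_j=g_j\circ\iota$ and $H_j=\Ext g_j$, so that $\Ext f_j=H_j\circ\iota$.

Let $X$ be the space of harmonic functions in $\W^{1,2}(O)$ that vanish on $\partial C$, normed by $\|\nabla U\|_2$. Let $b_j$ be the norm of the functional $\fra(\cdot,g_j)$ on $X$. By \eqref{scale}, $b_j\gtrsim2^{-\eps j}$. Consequently $b_j\ge\frac14b_{j-1}$ for infinitely many $j$, and we keep only these. We claim that
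\begin{equation}\label{Hj}
\|H_j\|_{\W^{1,2}(\Omega')}\lesssim b_j\lesssim\|H_j\|_{\L^2(\Omega')}.
\end{equation}

For the first inequality, let $\Psi\in\L^2(\Omega')$. Let $U\in\W^{1,2}_0(\Omega)$ solve $\fra(U,v)=\int_{\Omega'}\Psi\cdot\overline{\nabla v}$ for all $v\in\W^{1,2}_0(\Omega)$. Then $U(\cdot/2)\in X$. Taking $v=H_j-g_j$ and using \eqref{scale}, we find
\[
\Bigl|\int_{\Omega'}\Psi\cdot\overline{\nabla H_j}\Bigr|=|\fra(U,g_j)|\lesssim b_{j-1}\|\Psi\|_2\lesssim b_j\|\Psi\|_2.
\]
As $H_j$ vanishes on $\Gamma\setminus\frac12B$, Poincar\'e's inequality gives the first inequality.

For the second, let $U\in X$, and let $\eta\in\mathrm C_0^\infty(B)$ be real and equal to $1$ on $\frac34B$. Then $\eta U$ and $\eta(g_j-H_j)$ belong to $\W^{1,2}_0(O)$. Therefore
\[
\fra(U,g_j)=\fra(U,\eta H_j)-\fra(\eta U,H_j).
\]
The right-hand side is an integral over the support of $\nabla\eta$. By Caccioppoli's inequality, it is $\lesssim\|\nabla U\|_2\|H_j\|_{\L^2(\Omega')}$. This proves \eqref{Hj}.

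By \eqref{Hj}, a subsequence of $H_j/b_j$ converges in $\L^2(\Omega')$, and locally in $\mathrm C^1$, to a harmonic function $Z\neq0$. It vanishes on $\Gamma\setminus\frac12\overline B$, so it is not constant. By analyticity, there is a point of $\Omega'\cap\iota\Omega'$ where both $\nabla Z$ and $\nabla(Z\circ\iota)$ are non-zero.

The symmetric tensor product of two non-zero vectors is non-zero. Hence there is a smooth real symmetric matrix field $A'$, supported in a small ball around this point, with
\[
c:=\int A'\nabla(Z\circ\iota)\cdot\overline{\nabla Z}\ne0.
\]
For small $\tau>0$, let $\frb_\tau$ and $\Ext_\tau$ belong to the coefficients $A+\tau A'$. The energy estimate gives $\|\nabla(\Ext_\tau f_j-\Ext f_j)\|_2\lesssim\tau\|A'\nabla\Ext f_j\|_2\lesssim\tau b_j$. By symmetry,
\[
\frb_\tau(f_j,g_j)-\frb(f_j,g_j)=\tau\int A'\nabla\Ext_\tau f_j\cdot\overline{\nabla H_j}=\tau b_j^2\bigl(c+o(1)+O(\tau)\bigr)
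\]
as $j\to\infty$. Fix a small $\tau$. Then for at least one of $A$ and $A+\tau A'$ we have $|(\N f_j,g_j)|\gtrsim2^{-2\eps j}$ for infinitely many $j$.

We apply Lemma~\ref{lem:taylor} to this system. Since $\|f_j\|_p\|g_j\|_{q'}\approx2^{j(\frac nq-\frac np)}$, estimates of order $\gamma$ would imply
\[
(1+3\eps)\bigl(\gamma+\tfrac nq-\tfrac np\bigr)\le1+5\eps+\tfrac nq-\tfrac np.
\]
If $\gamma>1$, this is false for small $\eps$.

\textbf{Case (iii).} Now $n\ge3$, and by duality we may assume $q>2^*$. If $p>2^*$, then $1+\frac np-\frac n2<0$, and Case (i) applies. So let $p\le2^*$. Choose $\vartheta\in(0,1)$ with $\vartheta(\frac np-\frac nq)<1$, and define $q_1>2^*$ by $\frac1{q_1}=\frac{1-\vartheta}{2^*}+\frac\vartheta q$.

Let $\Omega=O$, and take $A$ and $W$ from Theorem~\ref{thm:sing}(ii) with $\frac n2-1-\eps>\frac n{q_1}$. Let $w$ be the trace of $W$. By Remark~\ref{rem:W} and \eqref{hom}, $w\notin\L^{q_1}$. On the other hand, $w\in\dom(\N)$ and $h=\N w$ is bounded. Corollary~\ref{cor:local}(i) gives $w\in\L^{2^*}\subseteq\L^p$.

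Suppose that $\|\e^{-t\N}\|_{p\to q}\lesssim t^{\frac nq-\frac np}$ for $t\le1$. By Theorem~\ref{thm:main}, $\|\e^{-t\N}h\|_{2^*}\lesssim1$. H\"older's inequality then gives $\|\e^{-t\N}h\|_{q_1}\lesssim t^{-\vartheta(\frac np-\frac nq)}$, which is integrable. Hence
\[
w=\e^{-\N}w+\int_0^1\e^{-t\N}h\,dt\in\L^{q_1},
\]
a contradiction.
\end{proof}

In Case (i) the function $f$ is continuous. So for $n\ge3$, the choice $p=q=\infty$ also rules out a strongly continuous semigroup on $\mathrm C(\Gamma)$.

\begin{remark}\label{rem:laplace}
For every $n\ge1$ and $q>2$, the $\L^2\to\L^q$ estimate of order $1+\frac n2-\frac nq$ can fail for the Laplacian. Let $\Omega$ be the product of $(0,1)^{n-1}$ and the plane sector $\{\varrho\e^{i\phi}:0<\varrho<1,\ 0<\phi<\alpha\}$, where $\pi<\alpha<2\pi$. Let $f$ be the trace of $\varrho^{\pi/\alpha}\sin(\pi\phi/\alpha)$. Then $f\in\dom(\N)$, and $f$ vanishes near a small surface ball $F$ centered on the edge. The estimate would give $\|\ind_F\e^{-t\N}f\|_q\lesssim t$, and hence $\N f\in\L^q(F)$. But $|\N f|\approx\varrho^{\pi/\alpha-1}$ on $F$, which is not in $\L^q$ for $\alpha$ close to $2\pi$.
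\end{remark}

\section{Rough coefficients}\label{sec:rough}

We now drop Assumption (S).

\begin{proposition}
Let $A$ be bounded, measurable and complex, and satisfy \eqref{ell}. Then $\{\e^{-t\N}\}_{t>0}$ satisfies $\L^2\to\L^2$ off-diagonal estimates of some order $\alpha>0$.
\end{proposition}

\begin{proof}
The numbers $A\xi\cdot\overline\xi$ lie in a sector of half-angle $\theta<\pi/2$. Fix $\omega\in(\pi/2,\pi-\theta)$. For $|\arg\lambda|\le\omega$ there is a unimodular $\zeta$ with $\Re(\zeta A\xi\cdot\overline\xi)\gtrsim|\xi|^2$ and $\Re(\zeta\lambda)\gtrsim|\lambda|$. This replaces \eqref{sector}.

Let $U$ be a $\lambda$-solution in $D_3$ with datum $0$. Let $\eta$ be a cut-off equal to $1$ on $D_1$ and to $0$ outside $D_2$. Put $h=|\lambda|^{-1}$ and $\varpi[x',s]=(s+h)^{-\alpha}$, where $0<\alpha\le\frac12$. Testing with $\eta^2\varpi U$ gives, with a constant independent of $\alpha$,
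\[
\int\varpi|\nabla(\eta U)|^2+h^{-1-\alpha}\int_{Q_2}|\eta u|^2\lesssim\int_{D_2}\varpi|U|^2+\alpha^2\int\frac{\varpi|\eta U|^2}{(s+h)^2}.
\]
On each vertical line, integration by parts yields the Hardy inequality
\[
\int_0^\infty\frac{\varpi|v|^2}{(s+h)^2}\,ds\le2h^{-1-\alpha}|v(0)|^2+4\int_0^\infty\varpi|v'|^2\,ds.
\]
So for small $\alpha$ the last term above can be absorbed. By the trace and Caccioppoli inequalities, $\int_{D_2}s^{-\alpha}|U|^2\lesssim\|U\|^2_{\L^2(D_3)}$. Thus
\[
\|u\|_{\L^2(Q_1)}\lesssim|\lambda|^{-\frac{1+\alpha}2}\|U\|_{\L^2(D_3)}.
\]

After rescaling, this is Corollary~\ref{cor:local}(ii) for $q=2$, with $a(2)$ replaced by $\frac{1-\alpha}2$. It also holds for the adjoint system. The proof of Lemma~\ref{lem:far}, with $V$ solving the adjoint problem, now gives \eqref{block} for $p=q=2$ and $z>0$, with exponent $\alpha$. Since $\e^{-t\N}$ is contractive on $\L^2$, the decomposition \eqref{decomp} finishes the proof.
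\end{proof}

\begin{remark}
Order one can fail even for real symmetric equations with continuous coefficients. Let $f\ge0$ be Lipschitz and non-zero, and let $g\ge0$ be Lipschitz and supported at a fixed distance from the support of $f$. Estimates of order one give $|\frb(f,g)|\lesssim\|g\|_2$ as $t\to0$. By the maximum principle, $\Ext f$ dominates a multiple of the Green function away from its pole. Hence $-\frb(f,g)$ dominates a multiple of the integral of $g$ against elliptic measure. This forces elliptic measure to be absolutely continuous with respect to surface measure, which is false for the examples of Caffarelli, Fabes and Kenig \cite{CFK}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{An} P.~M. Anselone, \emph{Collectively Compact Operator Approximation Theory and Applications to Integral Equations}, Prentice-Hall, 1971.

\bibitem{BO} S.~Bechtel and E.~M. Ouhabaz, \emph{Off-diagonal bounds for the Dirichlet--to--Neumann operator on Lipschitz domains}, arXiv:2207.09115.

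\bibitem{CFK} L.~Caffarelli, E.~Fabes and C.~Kenig, \emph{Completely singular elliptic-harmonic measures}, Indiana Univ. Math. J. \textbf{30} (1981), 917--924.

\bibitem{CM} M.~Costabel and A.~McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. \textbf{265} (2010), 297--320.

\bibitem{DK} B.~Dahlberg and C.~Kenig, \emph{$L^p$ estimates for the three-dimensional systems of elastostatics on Lipschitz domains}, Lecture Notes in Pure and Appl. Math. \textbf{122}, Dekker, 1990, 621--634.

\bibitem{DKV} B.~Dahlberg, C.~Kenig and G.~Verchota, \emph{The Dirichlet problem for the biharmonic equation in a Lipschitz domain}, Ann. Inst. Fourier \textbf{36} (1986), 109--135.

\bibitem{EO1} A.~F.~M. ter Elst and E.~M. Ouhabaz, \emph{Dirichlet-to-Neumann and elliptic operators on $C^{1+\kappa}$-domains: Poisson and Gaussian bounds}, J. Differential Equations \textbf{267} (2019), 4224--4273.

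\bibitem{EO2} A.~F.~M. ter Elst and E.~M. Ouhabaz, \emph{Commutator estimates and Poisson bounds for Dirichlet-to-Neumann operators with variable coefficients}, arXiv:2404.18272.

\bibitem{Gia} M.~Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.

\bibitem{GLY} L.~Grafakos, L.~Liu and D.~Yang, \emph{Vector-valued singular integrals and maximal functions on spaces of homogeneous type}, Math. Scand. \textbf{104} (2009), 296--310.

\bibitem{KS} C.~Kenig and Z.~Shen, \emph{Layer potential methods for elliptic homogenization problems}, Comm. Pure Appl. Math. \textbf{64} (2011), 1--44; arXiv:0910.4169.

\bibitem{KW} P.~C. Kunstmann and L.~Weis, \emph{Maximal $L_p$-regularity for parabolic equations, Fourier multiplier theorems and $H^\infty$-functional calculus}, Lecture Notes in Math. \textbf{1855}, Springer, 2004, 65--311.

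\bibitem{MNP} V.~G. Maz'ya, S.~A. Nazarov and B.~A. Plamenevskii, \emph{On the singularities of solutions of the Dirichlet problem in the exterior of a slender cone}, Mat. Sb. \textbf{122(164)} (1983), 435--457.

\bibitem{PV1} J.~Pipher and G.~Verchota, \emph{The Dirichlet problem in $L^p$ for the biharmonic equation on Lipschitz domains}, Amer. J. Math. \textbf{114} (1992), 923--972.

\bibitem{PV2} J.~Pipher and G.~Verchota, \emph{Maximum principles for the polyharmonic equation on Lipschitz domains}, Potential Anal. \textbf{4} (1995), 615--636.

\bibitem{Sh1} Z.~Shen, \emph{The $L^p$ Dirichlet problem for elliptic systems on Lipschitz domains}, Math. Res. Lett. \textbf{13} (2006), 143--159.

\bibitem{Sh2} Z.~Shen, \emph{Commutator estimates for the Dirichlet-to-Neumann map in Lipschitz domains}, arXiv:1308.6226.

\bibitem{We} L.~Weis, \emph{Operator-valued Fourier multiplier theorems and maximal $L_p$-regularity}, Math. Ann. \textbf{319} (2001), 735--758.

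\end{thebibliography}

\end{document}
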